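\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Tent-transformed lattices for total degree interpolation\\ on the cube in every dimension}
\author{Claude}
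\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every dimension $d$ and for every degree $n$, the cube contains a unisolvent set for polynomials of total degree $n$ whose Lebesgue constant is bounded by a power of $\log n$. Up to the value of the exponent, this solves the problem of finding higher-dimensional counterparts of the Padua points. Our nodes lie on or near lines of tent-transformed shifted lattices. Trigonometric interpolation along these lines determines most of the polynomial. The rest is recovered by coupling the lines at the points where the tent transformation makes them cross.
\end{abstract}

\section{Introduction}

This paper is concerned with Lagrange interpolation on $[-1,1]^d$ from the space $\Pi_n$ of real polynomials of \emph{total degree} at most $n$. We take our nodes on or near \emph{tent-transformed shifted lattices}. A set $X$ of $\binom{n+d}{d}$ points is \emph{unisolvent} if the interpolation problem on $X$ is uniquely solvable. The uniform norm $\Lambda(X)$ of the interpolation operator is its \emph{Lebesgue constant}. The interpolation error exceeds the error of best approximation by at most the factor $1+\Lambda(X)$.

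For $d=1$ the Chebyshev points give $\Lambda(X)=\cO(\log n)$. For $d=2$ the \emph{Padua points} give $\cO((\log n)^2)$, see \cite{BCDVX,CDV}. Finding comparable nodes in higher dimensions is a long-standing problem, see, e.g., \cite{BBCL,BDV,GT} and the recent account in \cite{BDS}. Logarithmic bounds are known if one uses more points than $\dim\Pi_n$, as in hyperinterpolation \cite{BDV}. They are also known for the Lissajous--Chebyshev nodes \cite{DE,DEKL}, which for $d\ge3$ interpolate from other polynomial spaces. For $\Pi_n$ itself and $d\ge3$, the published bounds known to us are powers of $n$. Fekete points give $\cO(n^d)$, and grids built from Leja sequences give larger powers, see \cite{CP,HH}. We will show that, for every $d$ and every $n\ge2$, some unisolvent set satisfies
\[
 \Lambda(X)\,\le\,C_d\,(\log n)^{C_d}.
\]
The exponent cannot be smaller than $d$. We do not determine its best value.

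Our starting point is the approach of Cools, Kuo, Nuyens and Suryanarayana \cite{CKNS} to integration and approximation in cosine spaces. The tent transformation $\psi(x)=1-|2x-1|$ turns a product of half-period cosines into an average of exponentials over all sign changes:
\begin{equation}\label{tent}
 \prod_{j=1}^d\cos(\pi k_j\psi(x_j))\,=\,2^{-d}\sum_{\sigma\in\{\pm1\}^d}\exp(2\pi\ii\,\sigma(k)\cdot x).
\end{equation}
Sampling on a tent-transformed lattice thus becomes a question about aliasing on the torus. We use this connection, and also its geometric side: parallel lattice lines, which are disjoint on the torus, cross each other after the transformation.

We will first sample along such lines and at their crossings. This uses no superfluous points, and it determines a polynomial modulo a thin subspace $\cD$.

The second part of the paper deals with $\cD$. On a shifted lattice we construct a well-conditioned system of coordinates for it. These coordinates are not point evaluations, but they can be computed by a sparse system of linear equations. We then make the interpolation conditions themselves carry out this computation. A line from which a few nodes are withheld transmits values, and an additional node next to a crossing imposes a linear relation between two lines.

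Several ingredients are borrowed. Placing nodes on a succession of curves is classical \cite{Bos}, and sampling at crossings is the principle behind the Padua points. Our nested angles are of the kind studied in \cite{CP}. Letting nodes approach a curve is in the spirit of \cite{AH}. The splitting of a spectrum according to its aliasing pattern is related to \cite{KN}, and Lemma~\ref{filter} is a simple form of the fast multipole method \cite{GR}.

The paper is organized as follows. Section~\ref{sec:set} fixes the notation and gives two univariate lemmas. Section~\ref{sec:lines} treats sampling along lines, and Section~\ref{sec:rest} treats the subspace $\cD$. Lower and upper bounds for interpolation follow in Section~\ref{sec:int}, and Section~\ref{sec:conc} concludes.

\section{Problem setting}\label{sec:set}

Let $d\ge3$ be fixed and let $n$ be large. As in \eqref{tent}, we identify $f\in\Pi_n$ with the function $f(\cos\theta_1,\dots,\cos\theta_d)$ on $\T^d=(\R/2\pi\Z)^d$. Then $\Pi_n$ is spanned by
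\[
 T_k(\theta)\,:=\,\prod_{j=1}^d\cos(k_j\theta_j),\qquad k\in\Z_+^d,\quad |k|:=\sum_j|k_j|\le n,
\]
and points which differ by sign changes represent the same node. We write $\tau:=\theta_d$ and $\one:=(1,\dots,1)$, and $\be_j$ for the unit vectors. A prime on a vector deletes its last coordinate. The maximum norm is $\|\cdot\|$ and the root-mean-square norm is $\|\cdot\|_2$.

It suffices to find a set $X$ with $|X|\le\dim\Pi_n$ and $\|f\|\le\Lambda\max_X|f|$ for all $f\in\Pi_n$. Such a set is unisolvent, and $\Lambda(X)\le\Lambda$.

Put $A:=d+1$. Let $B$ be a power of $2$, and let $m$ be the power of $3$ for which
\[
 2^dAB\,\le\,\beta:=\frac{n}{2m}\,<\,3\cdot2^dAB.
\]
The letters $c,C$ denote positive constants depending only on $d$, as do all implied constants. We write $K_0$ for a quantity bounded by $(\log n)^C$, and $K$ for one bounded by $(B\log n)^C$. All of these may change from line to line. In Theorem~\ref{large} we will take $B$ to be of the order of a large power of $\log n$, so it matters that $K_0$ does not depend on $B$.

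Let $\cT_\nu$ be the span of $e^{\ii k\tau}$ for $k=-(\nu-1)/2,\dots,(\nu-1)/2$. We freely use Bernstein's inequality. We also use that, in degree $\cO(n)$, equispaced interpolation and the projections onto frequency sets $\{k:v\cdot k\in I\}$ have norm $\cO(\log n)$, where $I$ is an interval and $v\in\{0,\pm1\}^d$.

\begin{lemma}\label{div}
Let $S(\tau)=\prod_{s=1}^r2\sin((N\tau-a_s)/2)$ with $r=\cO(1)$ even and $N\le n$. Write a trigonometric polynomial as $u=Sq+\rem u$, where $\rem u$ has frequencies in $[-rN/2,rN/2)$.
\begin{enumerate}
\item[\textnormal{(a)}] If $\deg u\le bN$ with $b\ge1$, then $\|q\|_2+\|\rem u\|_2\le(2b)^C\|u\|_2$.
\item[\textnormal{(b)}] If distinct $a_s$ are $\delta$-separated modulo $2\pi$, with $\delta\le1$, then
\[
 \|\rem u\|\,\le\,(\delta^{-1}\log n)^C\max N^{-l}|u^{(l)}(\tau)|,
\]
where $\tau$ runs over the zeros of $S$ and $l$ is less than the multiplicity.
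\end{enumerate}
\end{lemma}

\begin{proof}
With $z=e^{\ii\tau}$ write $u=U(z,z^N)$, where $U(z,w)=\sum_{0\le k<N}z^kU_k(w)$. The division acts on each $U_k$ separately. The remainder is a Hermite interpolant at $r$ points of the unit circle, and the divided differences involved are at most $(2b)^C\|U_k\|_2$. Each exact division by a linear factor costs $\cO(b)$. This gives (a).

For (b) assume $u=\rem u$. At a zero $w_s$, the polynomial $U(\cdot,w_s)$ agrees with $u$ at $N$ equispaced points, which bounds it. Bernstein's inequality then lets us bound the derivatives $\partial_w^lU(\cdot,w_s)$ one after another. It remains to interpolate in $w$.
\end{proof}

\begin{lemma}\label{grid}
Let $\nu=\cO(n)$, and let $F\subset\T$ have at most $b\ge1$ points in each arc of length $1/\nu$. There are points $\tau_1,\dots,\tau_\nu$, at distance at least $c/(b\nu\log n)$ from $F$, at which interpolation from $\cT_\nu$ has norm $\cO(\log n)$, and such that $Z_1(\tau):=\prod_l2\sin((\tau-\tau_l)/2)$ satisfies $|Z_1(\tau)|\asymp\nu\dist(\tau,\{\tau_l\})$. If $F=-F$ and $\nu$ is even, the points can be chosen in pairs $\pm\tau_l$.
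\end{lemma}

\begin{proof}
Move the points $\pi(2l+1)/\nu$ away from $F$, each by at most $c/(\nu\log n)$. By Bernstein's inequality this at most doubles the Lebesgue constant. Apart from the factor belonging to the nearest point, it changes $|Z_1|$ by a factor $\exp(\cO(\sum_{l\le\nu}1/(l\log n)))\asymp1$.
\end{proof}

\section{Sampling along tent-transformed lattice lines}\label{sec:lines}

\subsection{Decomposition of the polynomial space}

A \emph{block} is a dyadic interval of integers in $I_\infty:=[0,2^{d+2}AB)$ of length at most $B$. It is \emph{large} if its length is $B$. For each coordinate $j<d$ we attach an angle $\alpha_J\in(0,\pi)$ to every block $J$, and we suppress $j$ in the notation. The $\cO(1)$ angles of the large blocks in all coordinates are fixed constants. We choose them, and one more constant $t_*$, so that together with $\pi$ they are linearly independent over $\mathbb{Q}$. The left and right halves of a block $J$ get the angles $\alpha_J/2$ and $\pi-\alpha_J/2$.

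With $N=m|J|$, let $\Phi_J$ be the set of the $2N$ zeros of $e_J(\phi):=2\cos N\phi-2\cos\alpha_J$, and put
\begin{align*}
 E_J\,:=\,e_J(\theta_j-\tau)\,e_J(\theta_j+\tau)
 &\,=\,4\prod_\pm\big(\cos N\theta_j-\cos(N\tau\pm\alpha_J)\big)\\
 &\,=\,\prod_{\phi\in\Phi_J}2\big(\cos\theta_j-\cos(\tau+\phi)\big).
\end{align*}
The function $e_J$ is the product of the functions of the two halves of $J$. We may therefore define $e_I$ and $E_I$ multiplicatively for any interval $I\subset I_\infty$. If the endpoints of $I\ne\emptyset$ are multiples of a block length $\mu$, then $I$ is a union of $\cO(\log(2|I|/\mu))$ blocks, so that
\begin{equation}\label{upper}
 \|e_I\|\,\le\,(2|I|/\mu)^C.
\end{equation}
Put $\omega_k:=E_{[0,k)}$ and $\Omega_\kappa:=\prod_{j<d}\omega_{\kappa_j}$.

A \emph{cube} $Q=Q_1\times\dots\times Q_{d-1}$ is a product of blocks of a common length $\mu_Q$. Let $\kappa_Q$ be its lowest corner, and put $\Omega_Q:=\Omega_{\kappa_Q}$, $N_Q:=m\mu_Q$ and $h_Q:=n-2m|\kappa_Q|$. The \emph{curve} $\cC_Q$ is the union of the lines
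\[
 \ell_\phi\,:=\,\{(\tau+\phi_1,\dots,\tau+\phi_{d-1},\tau):\tau\in\T\},\qquad\phi_j\in\Phi_{Q_j}.
\]
The lines $\ell_\phi$ and $\ell_{-\phi}$ give the same nodes, and we only sample on one line of each such pair.

Let $V(N,h)$ consist of the polynomials of total degree at most $h$ and of degree less than $2N$ in each of the first $d-1$ variables. The total degree of $E_J$ equals its degree in the $j$th variable. Hence, for any partition of $I_\infty^{d-1}$ into cubes, repeated division gives a unique expansion
\[
 f\,=\,\sum_Q\Omega_Qf_Q,\qquad f_Q\in V(N_Q,h_Q),
\]
and $f_Q$ does not depend on the rest of the partition. The same applies in a single variable, with blocks in place of cubes.

Call $Q$ \emph{good} if $|\kappa_Q|+A\mu_Q\le\beta$. Subcubes of good cubes are good, so the maximal good cubes partition $\{\kappa:|\kappa|\le\beta-A\}$. We call them \emph{large} if $\mu_Q=B$ and \emph{small} otherwise. There are $\cO(1)$ large cubes. By maximality, a small cube has $2AN_Q\le h_Q<4AN_Q$. We obtain
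\begin{equation}\label{split}
 \Pi_n\,=\,\bigoplus_{Q\text{ large}}\Omega_QV(N_Q,h_Q)\ \oplus\ \cS\ \oplus\ \cD,
\end{equation}
where $\cS$ collects the small cubes and $\cD$ collects the indices with $|\kappa|>\beta-A$.

For distinct maximal good cubes, write $Q'\prec Q$ if $\kappa_{Q'}\le\kappa_Q$ componentwise. If $\Omega_{Q'}$ does not vanish on $\cC_Q$, then $\kappa_{Q'}\le\kappa$ for some $\kappa\in Q$. In that case the cube of side $\mu_Q$ containing $\kappa_{Q'}$ is good, so $\mu_{Q'}\ge\mu_Q$ and $Q'\prec Q$. In particular $\cS$ vanishes on the curves of the large cubes. Likewise $\cD$ vanishes on the curves of all good cubes.

A value $\tau$ is \emph{$j$-admissible} if $2mB\tau$ has distance at least $1/K$, modulo $2\pi$, from all $\pm\alpha_J\pm\alpha_{J'}$, where $J,J'$ are large blocks of coordinate $j$, possibly equal.

\begin{lemma}\label{newton}
Let $\tau$ be $j$-admissible. Then $|\partial_j\omega_k|\ge m/K$ at the zeros of $\omega_k(\cdot,\tau)$. For every cosine polynomial $u$ in $\theta_j$ and every block $I$,
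\[
 \|u_I\|\,\le\,K\max\{|u(\tau+\phi)|:\phi\in\Phi_{\{k\}},\ k\le\max I\}.
\]
\end{lemma}

\begin{proof}
The first claim holds for $E_{I_\infty}$ by admissibility, and then for $\omega_k$ by \eqref{upper}. Regard $\omega_k$ as a polynomial of degree $\cO(B)$ in $y=\cos m\theta_j$. It follows that the Lagrange polynomials at its zeros $y_l$ are bounded by $K$ on $[-1,1]$.

Write $u=\sum_{a<m}\cos(a\theta_j)p_a(y)$, and let the maximum in the statement be $1$. For $k\le\max I+1$, the function $\sum_a\cos(a\theta_j)p_a(y_l)$ agrees with $u$ where $y=y_l$. It is bounded by $K$ by Lemma~\ref{div}(b). Hence so is the remainder of $u$ modulo $\omega_k$. Now $\omega_{\min I}u_I$ is a difference of two such remainders. Every arc of length $1/(2n)$ contains a point with $|E_{I_\infty}|\ge c$, and there $|\omega_{\min I}|\ge1/K$. Bernstein's inequality completes the proof.
\end{proof}

On a line of $\cC_Q$ put, with $N=N_Q$,
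\[
 Z_0(\tau)\,:=\,\sin^{d-1}(N\tau)\prod_{j<d}\sin(N\theta_j).
\]
A zero of $\sin(N\theta_j)$, $1\le j\le d$, is a \emph{crossing of type $j$}. By the choice of the angles, crossings of different types are $1/(KN)$-separated, and at a crossing of type $i<d$ the value $\tau$ is $j$-admissible for all other $j<d$. The \emph{crossing conditions} of $Q$ are the functionals $n^{-l}\partial_{\one}^lf$ at the zeros of $Z_0$ on all lines, with $l$ less than the multiplicity. Let $\delta_Q$ be the dimension of their span, as functionals on all polynomials.

\begin{lemma}\label{count}
For $N=N_Q$ and $h\ge2(d-1)N$ we have
\[
 \delta_Q+\tfrac12(2N)^{d-1}\big(2h+1-4(d-1)N\big)\,\le\,\dim V(N,h).
\]
\end{lemma}

\begin{proof}
Both sides grow by $(2N)^{d-1}$ when $h$ grows by one. Every polynomial agrees on $\cC_Q$ with an element of some $V(N,h)$. So we may take $h$ so large that the crossing conditions have rank $\delta_Q$ on $V(N,h)$. For a real trigonometric polynomial $q$ of degree at most $h-2(d-1)N$, consider
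\[
 q(\tau)\prod_{j<d}\frac{E_{Q_j}\,\sin(\tau+\phi_j)}{\cos\theta_j-\cos(\tau+\phi_j)}
\]
and add its image under $\tau\mapsto-\tau$. The sum lies in $V(N,h)$. It is a non-zero constant multiple of $Z_0q$ on $\ell_\phi$, and it vanishes on all lines of $\cC_Q$ other than $\ell_{\pm\phi}$. This gives a subspace of the kernel of the required dimension.
\end{proof}

We will work with families of functionals that consist of the crossing conditions of some cubes and of further conditions. The \emph{size} of such a family is the sum of the $\delta_Q$ plus the number of further conditions. We write $\Delta(f)$ for the largest modulus of a functional of the family at $f$.

\subsection{Upper bound for the small cubes}

The coefficients $f_Q$ will be recovered in the order $\prec$. This order has chains of length about $\log B$, so on average we can only afford a constant factor per step.

Put $\rho(I):=|I|/\sin\alpha_I$ for a block, and $\rho(I_\infty):=CB$ with $C$ large. Then $\rho$ is increasing under inclusion. For small cubes $Q'\prec Q$, let $\rho_j:=\mu_{Q'}$ if $Q_j'$ and $Q_j$ start at the same point. Otherwise let $\rho_j:=\rho(I^*)$, where $I^*$ is the smallest block containing both, or $I_\infty$ if there is none. Define
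\[
 \Theta(Q',Q)\,:=\,\prod_{j<d}\frac{2\rho_j}{\mu_Q}.
\]

\begin{lemma}\label{chain}
At most $K$ chains of small cubes end at a given cube. Along each of them, the product of the factors $\Theta$ is at most $K$.
\end{lemma}

\begin{proof}
If $Q'\prec Q$ are small, then $|\kappa_Q-\kappa_{Q'}|\le2A\mu_{Q'}$. So $Q$ has $\cO(1)$ small predecessors of each side length, which gives the first claim.

Fix a chain and a coordinate. Let $I_s$ be the successive blocks, with starting points $k_s$ and lengths $\mu_s$. The lengths do not increase, each occurs $\cO(1)$ times, and $0\le k_t-k_s\le2A\mu_s$ for $t\ge s$. The steps with $k_s=k_{s-1}$ contribute at most $K$ by telescoping. For the other steps, let $I_s^*$ be the interval $I^*$ of the pair $I_{s-1},I_s$. It suffices to show that, for each block length $\nu$, only $\cO(1)$ of these steps have $\mu_s\le\nu\le c\rho(I_s^*)$.

After discarding $\cO(1)$ steps we have $\mu_{s-1}<\nu/2$, and all positions lie in an interval of length $\cO(\nu)$. If $|I_s^*|\ge\nu$, then $(k_{s-1},k_s]$ contains a multiple of $\nu/2$. This happens $\cO(1)$ times.

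Otherwise let $x$ be the starting point of the parent of $I_s^*$, and let $J$ be the largest block starting at $x$. It is large or a right half, so $\alpha_J\ge c$. Halving the angles gives $\rho(I_s^*)\le C|J|$. Hence $\nu$ divides $x$, and there are $\cO(1)$ possible $x$. Fix one, and let $s_0$ be its first step. Then $k_{s_0}-x\ge\mu_{s_0}$, so from then on $k_s-x$ grows by at most a bounded factor. If a later step has $I_s^*=I_{s-1}$, then $\mu_{s_0}\le k_{s-1}-x\le\mu_{s-1}$, which happens $\cO(1)$ times. If it has $I_s^*\ne I_{s-1}$, it passes the midpoint of $I_s^*$. This midpoint is $x+2^l$ or $x+3\cdot2^l$ for some $l$, and only $\cO(1)$ such points are within reach.
\end{proof}

\begin{theorem}\label{small}
The crossing conditions of the small cubes can be supplemented by point evaluations on their curves, to a family of size at most $\dim\cS$, such that $\|f\|\le K\Delta(f)$ for all $f\in\cS$.
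\end{theorem}

\begin{proof}
Choose $r\in[m,2m)$ such that $m$ divides $2(n-r)+1$. In Steps 1 to 4 we treat $\cS':=\cS\cap\Pi_{n-r}$.

\emph{Step 1: the nodes.} Let $Q$ be small, with $\mu=\mu_Q$ and $N=N_Q$. The number $\nu:=2(h_Q-r)+1-4(d-1)N\asymp N$ is a multiple of $m$. On each line with $N\phi_1\equiv\alpha_{Q_1}$ take $\nu$ equispaced points. Move each by at most $c/N$, to a point where
\begin{equation}\label{free}
 |Z_0|\ge c'\qquad\text{and}\qquad|e_I(\phi_j+2\tau)|\ge c'(\mu/|I|)^C
\end{equation}
for all $j<d$, all blocks $I\supseteq Q_j$ and $I=I_\infty$. This is possible for a small constant $c'$: each function is a product of $\cO(1)$ sines of frequency at least $N$, so the excluded proportions of the arc are bounded by a small geometric series. We call these points the \emph{free nodes}. Since \eqref{free} depends only on $m\theta$ modulo $2\pi$, we can choose them invariant under the lattice $(2\pi/m)\Z^d$. By Lemma~\ref{count} the size of the family is at most $\dim\cS'$.

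For small $c$, Bernstein's inequality in $L_2$ shows that the root mean square over the free nodes of a line is equivalent to $\|\cdot\|_2$ on $\cT_\nu$. In degree $bN$, $b\ge1$, it is at most $Cb\|\cdot\|_2$.

Let $k$ be the starting point of $Q_j$ and let $k'<k$ be a multiple of $\mu$. Let $I^*$ be a block, or $I_\infty$, containing $k'$ and $Q_j$. On a line, $\omega_k/\omega_{k'}=e_{[k',k)}(\phi_j)\,e_{[k',k)}(\phi_j+2\tau)$. By \eqref{upper} we have $|e_{[k',k)}|\ge(\mu/2|I^*|)^C|e_{I^*}/e_{Q_j}|$. On $\Phi_{Q_j}$ the last quotient is at least $c|I^*|/\rho(I^*)$, by l'H\^opital's rule. At crossings of type $j$ or $d$ we have $\phi_j+2\tau\in\Phi_{Q_j}$. Together with \eqref{free}, this gives
\begin{equation}\label{ratio}
 |\omega_{k'}/\omega_k|\,\le\,(2\rho(I^*)/\mu)^C
\end{equation}
at the free nodes and at the crossings of types $j$ and $d$.

\emph{Step 2: passing between curves.} Let $\|\cdot\|_Q$ be the root mean square on $\cC_Q$. Let $Q'\prec Q$ be small, and let $P\subseteq Q'$ be a cube of side $\mu$ with $\kappa_P\le\kappa_Q$. We claim that
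\begin{equation}\label{transfer}
 \|f_{Q'}\|_Q+\|f_P\|_Q\,\le\,\Theta(Q',Q)^C\,\|f_{Q'}\|_{Q'}.
\end{equation}
If $Q_j'$ and $Q_j$ start at the same point, then $P_j=Q_j$. In this coordinate we merely restrict from $\Phi_{Q_j'}$ to a subset, at a cost of at most $\mu_{Q'}/\mu$.

In each other coordinate we first replace the mean over $\phi_j\in\Phi_{Q_j'}$ by the mean over $\T$. Put $N'=N_{Q'}$ and $\alpha=\alpha_{Q_j'}$, and fix $\tau$ and the other phases. By evenness, $f_{Q'}$ is known on the four cosets $N'\theta_j\equiv\pm N'\tau\pm\alpha$. Each residue class modulo $N'$ contains at most four of its frequencies. The corresponding Vandermonde determinant has modulus
\[
 64\sin^2\alpha\,\big|\sin^2(N'\tau)\sin(N'\tau+\alpha)\sin(N'\tau-\alpha)\big|.
\]
We apply Cramer's rule and Parseval's identity, and then remove the factors depending on $\tau$ by Lemma~\ref{div}(a). The replacement therefore costs $C/\sin^2\alpha$. Next, $f_P$ arises from $f_{Q'}$ by dividing by the polynomials $E_J$ of successive left halves. By Lemma~\ref{div}(a) each division costs a constant. Finally, restricting to $\Phi_{Q_j}$ costs at most $C\mu_{Q'}/\mu$. This proves \eqref{transfer}, and also $\|f_Q\|_2\le K\|f_Q\|_Q$.

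\emph{Step 3: a mean-square bound.} Let $f\in\cS'$ and fix a line of $\cC_Q$. On it $f=\sum_P\Omega_Pf_P$, summed over the cubes $P$ of side $\mu$ with $\kappa_P\le\kappa_Q$. The quotient $\omega_{k'}/\omega_k$ is a rational function of $w=e^{2\ii N\tau}$. Let $b_{j,k'}$ be the polynomial in $w$ of degree at most $d-1$ which interpolates it at the crossings of type $j$, and with multiplicity $d-1$ at $w=1$. In particular $b_{j,k}=1$. Put
\[
 G\,:=\,\sum_Pb_Pf_P,\qquad b_P\,:=\,\prod_{j<d}b_{j,\kappa_{P,j}}.
\]
The two interpolation points are $2\sin\alpha_{Q_j}$ apart. So \eqref{upper}, \eqref{ratio} and Bernstein's inequality give $\|b_{j,k'}\|\le K$, and $\|b_P\|\le\Theta(Q',Q)^C$ if $P$ lies in a small cube $Q'\prec Q$.

The crossing conditions take values $\cO(K\Delta(f))$ on $G$. Indeed, at a crossing of type $d$, the functions $G$ and $f/\Omega_Q$ agree up to order $d-2$. At a crossing of type $i<d$, sum first over $P_i$. This gives $1/\omega_{\kappa_{Q,i}}$ times a coefficient of the expansion of $f$ in the other $d-2$ variables, with $\theta_i$ and $\tau$ fixed. By Lemma~\ref{newton}, that coefficient is controlled by the values of $f$ with the same $\theta_i$ and $\tau$ on the curves $\cC_P$ with $P_i=Q_i$. Each such $P$ lies in a maximal good cube. So each of these points is a crossing of a small cube, or lies on the curve of a large cube, where $f=0$.

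Now divide by $Z_0$. Lemma~\ref{div}(b) gives $\|\rem G\|\le K\Delta(f)$. Lemma~\ref{div}(a) bounds the remainders of the terms $b_Pf_P$ with $P\ne Q$. This controls $\rem f_Q$. Write $f_Q=Z_0q+\rem f_Q$ with $q\in\cT_\nu$. At the free nodes, $q$ is controlled by \eqref{free}, \eqref{ratio} and
\[
 f_Q\,=\,f/\Omega_Q-\sum_{Q'\prec Q}(\Omega_{Q'}/\Omega_Q)f_{Q'}.
\]
Averaging over the lines and using \eqref{transfer}, we obtain
\[
 \|f_Q\|_Q\,\le\,K\Delta(f)+\sum_{Q'\prec Q,\ Q'\text{ small}}\Theta(Q',Q)^C\,\|f_{Q'}\|_{Q'}.
\]
Iterating and applying Lemma~\ref{chain} yields $\|f\|_2\le K\Delta(f)$ on $\cS'$.

\emph{Step 4: a uniform bound.} Sort the frequencies modulo $m$, so that $f(\theta)=F(\theta,m\theta)$ with
\[
 F(\theta,\vartheta)\,=\,\sum_{\xi\in\Z^d,\ \|\xi\|<m/2}e^{\ii\xi\cdot\theta}F_\xi(\vartheta).
\]
The space $\cS'$ consists of the sums $\sum_{a\in[0,m)^d}T_a(\theta)p_a(m\theta)$, where each $p_a$ ranges over a space depending only on $\lfloor(n-r-|a|)/m\rfloor$. The function $F_\xi$ involves only those $a$ with $a_j\in\{|\xi_j|,m-|\xi_j|\}$. So the space of possible $F_\xi$ depends only on the signs of the $\xi_j$ and on these integer parts. This divides the $\xi$ into $\cO(1)$ classes. Each is cut out by $\cO(1)$ half-spaces with normals in $\{0,\pm1\}^d$, so the projection onto it has norm at most $K_0$.

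Our conditions are derivatives $\partial_\sigma^l$ on complete cosets $m\theta\equiv\vartheta^0$, where we include all images under sign changes. Let $\mathcal{L}$ be the set of the corresponding functionals $\partial_\sigma^l$ at $\vartheta^0$, acting in $\vartheta$. Apply Step 3 to the part of $f$ which involves only the sign changes of one $\xi$. Since $F_\xi$ has degree $\cO(B)$, we get $\|F_\xi\|\le K\max_{L\in\mathcal{L}}|LF_\xi|$. By complex linearity this holds on the whole complexified space of the class of $\xi$. We may thus apply it, for each fixed $\theta$, to the part of $F$ belonging to that class. Hence
\[
 \|f\|\,\le\,K\max_{L\in\mathcal{L}}\|LF\|.
\]
Each $LF$ is a trigonometric polynomial in $\theta$ with frequencies $\|\xi\|<m/2$. On the coset $m\theta\equiv\vartheta^0$ it equals $m^{-l}\partial_\sigma^lf$, up to derivatives of the functions $LF$ of lower order. Equispaced interpolation and induction on $l$ give $\|LF\|\le K\Delta(f)$.

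\emph{Step 5: the last $r$ degrees.} Use Lemma~\ref{grid} to choose $2r$ values $\pm\tau_l$ which are $j$-admissible for all $j<d$ and have distance at least $1/(Km)$ from the last coordinates of all previous nodes. Their polynomial $Z_1$ has degree $r$ in $\cos\tau$. For each small $Q$, add the $r(2N_Q)^{d-1}$ points of $\cC_Q$ with $\tau=\tau_l$. The size is now at most $\dim\cS$.

For $f\in\cS$, divide every $f_Q$ by $Z_1$. This gives $f=f^0+Z_1f^1$ with $f^1\in\cS'$. Lemmas~\ref{newton} and~\ref{grid} give $\|f^0\|\le K\Delta(f)$. We have $\|Z_1\|\le C$, and $|Z_1|\ge1/K$ at the previous nodes. So Step 4 bounds $f^1$.
\end{proof}

\section{Sampling the remaining subspace}\label{sec:rest}

\subsection{Connection with shifted lattices}

The constructions of Section~\ref{sec:lines} depend on $\theta$ through $\vartheta=m\theta$, and they can be read in this variable, with $m=1$. Let $\cI_t$ be the space of cosine polynomials in $\vartheta$ of total degree at most $t$ whose expansion involves only indices with $|\kappa|>\beta-A$. Then
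\begin{equation}\label{Dform}
 \cD\,=\,\Big\{\sum_{a\in[0,m)^d}T_a(\theta)\,p_a(m\theta):p_a\in\cI_{(n-|a|)/m}\Big\}.
\end{equation}

Let $Q$ be a large cube. Its curve is a union of \emph{layers} $\{\theta:m\theta\in\gamma+2\pi\Z^d+\R\one\}$. A \emph{row in direction $j$} consists of the $B$ layers with $mB\phi_j\equiv\alpha_{Q_j}$ and with given values of $m\phi_i$ modulo $2\pi$ for $i\ne j$. The rows in one direction contain exactly one line of each pair $\ell_{\pm\phi}$. A point of $\cC_Q$ is \emph{regular} if $mB\tau\equiv t_*$. By the choice of the angles, $|\Omega_Q|\asymp1$ at regular points and at crossings, and $|Z_0|\asymp1$ at regular points.

A \emph{probe} of $Q$ is a pair $y=(\gamma,j)$, where $j<d$, $\gamma\in[-\pi,\pi]^d$, and $\gamma/m$ is a regular point of $\cC_Q$. We put
\[
 y(p)\,:=\,\partial_jp(\gamma),\qquad u_y(f)\,:=\,\Big(m^{-1}(\partial_jf)\big((\gamma+2\pi i)/m\big)\Big)_{i\in\Z_m^d}.
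\]
For $f$ as in \eqref{Dform}, all $p_a$ vanish at $\gamma$. So $u_y(f)$ consists of the values of $\sum_ay(p_a)T_a$ on a shifted lattice.

\begin{lemma}\label{probes}
There is a set $Y$ of probes such that $\|p\|\le K\max_{y\in Y}|y(p)|$ for all $p\in\cI_{2\beta}$. The probes of one cube have a common direction. They lie in distinct layers of the rows in that direction, with $\cO(1)$ probes per row.
\end{lemma}

\begin{proof}
Put $C_j:=2^{j-1}A=A+\sum_{i<j}C_i$. For direction $j$ choose $4A$ regular values $t$ of $\vartheta_d$. For each of them choose $4A$ phases $\phi$ with $B\phi\equiv\alpha_{[0,B)}$, all $16A^2$ phases being distinct. Take all points with $\vartheta_d=t$, $\vartheta_j=t+\phi$, and $\vartheta_i-t\in\Phi_{\{k_i\}}$ for the other $i<d$, where
\[
 B\le k_i<(C_i+1)B\quad(i<j),\qquad\sum_{j<i<d}k_i\le\beta-C_jB.
\]
These points lie on curves of good cubes of side $B$, and $j$ is the first zero coordinate of the corner. This gives the stated arrangement.

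Write $p=\sum_\kappa\Omega_\kappa p_\kappa$, where $\beta-A<|\kappa|\le\beta$ and $\deg p_\kappa<2A$, and let $\max_Y|y(p)|=1$. Every such $\kappa$ has $\kappa_j\ge C_jB$ for some $j$. We bound these $p_\kappa$ by $K$, by induction on $j$. After subtracting the terms already bounded, $p$ has degree less than $2C_iB$ in each variable $i<j$. Fix $t$ and $\phi$. Apply Lemma~\ref{div}(b) to $\partial_jp$ in the variables $i<j$, and then Lemma~\ref{newton} in all variables $i\ne j$, $i<d$. For every index with $\kappa_j\ge C_jB$, this bounds $\partial_j\sum_{\kappa_j}\omega_{\kappa_j}p_\kappa$, where the other entries of $\kappa$ are fixed.

The sum equals $\omega_kg$, where $k\ge B$ is its lowest index and $\deg g<2A$. At our points $\omega_k=0$ and $|\partial_j\omega_k|\ge1/K$. So $|g|\le K$ at all chosen $(\vartheta_j,\vartheta_d)$. The chosen values are $1/B$-separated, so $\|g\|\le K$. Finally, $\cO(1)$ divisions give the $p_\kappa$.
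\end{proof}

\subsection{Coordinates on a shifted lattice}

The elements of $\Z_m^d$ are called \emph{sites}. For $j<d$ and $s\in\{0,1\}$, let $R_j^s$ replace $i_j$ by $s-i_j$. A \emph{network} is an acyclic system of equations $z_a=\sum_bc_{ab}z_b$ whose variables are placed at sites. The input $u(i)$ is placed at site $i$, and some variables are designated as outputs. A non-zero $c_{ab}$ is an \emph{edge} from the site of $z_b$ to that of $z_a$. It is either a reflection $R_j^0$ or a translation by some $w\in\Z^d$. The network has \emph{cost} at most $\Gamma$ if the following hold.
\begin{enumerate}
\item[(N1)] The coefficients, the number of variables and of ends of edges at any site, and the number of different vectors $w$ are at most $\Gamma$.
\item[(N2)] For each $w$ and each $\sigma\in\{\pm1\}^d$, at most $\Gamma$ translations by $w$ start from any $\|w\|$ consecutive sites $i,i+\sigma,i+2\sigma,\dots$.
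\item[(N3)] If the inputs are bounded by $1$ and each equation holds up to an error of at most $1$, then all variables are bounded by $\Gamma$.
\end{enumerate}
A linear map is \emph{computable} if its norm is at most $K_0$ and, for every $\eta\in(0,1)$, it is within $\eta$ of the map given by a network of cost $(\eta^{-1}\log n)^C$. Here operator norms refer to maximum norms. Computability is preserved by composing $\cO(1)$ maps, by adding or listing $\cO(\log n)$ maps, and by separating real and imaginary parts.

Consider either all sites with a step $g\in\{0,\pm1\}^d$ that has some $g_j=1$ (and put $L=1$), or the sites with $L\mid i_d$ with the step $g=L\be_j$, where $L\mid m$. These sites split into cycles of length $N=m/L$. A \emph{filter} multiplies the $k$th Fourier coefficient on each cycle by $e^{\ii kt}$ for $k$ in an interval of at most $N$ integers, and deletes the other coefficients. Here $|t|\le2\pi/N$, and $t$ may depend on the cycle.

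\begin{lemma}\label{filter}
Filters are computable.
\end{lemma}

\begin{proof}
Index a cycle by $s=\lfloor i_j/L\rfloor$. Up to modulations of the input and the output, the kernel is a difference of two terms $G(s-s')$, where $G(s)=N^{-1}(e^{\ii(2\pi s/N+t)}-1)^{-1}$. For $2\le|s|\le N/2$ we have $G=\cO(1/|s|)$ and $G'=\cO(1/s^2)$.

Let $D$ be an integer of size $C\eta^{-1}\log n$. Pairs at distance at most $D$ get a direct edge with the exact kernel. For any other pair, take the largest $r$ for which the triadic intervals of length $3^r$ containing $s$ and $s'$ have cyclic index distance greater than $D$. That distance is at most $3D+2$. Replace $G(s-s')$ by its value at the left endpoints. Each $r$ contributes $\cO(1/D)$ to the operator norm of the error.

The resulting map is computed in three passes. We average over triadic intervals along the tree, form $\cO(D)$ bounded multiples of each average, and accumulate down the tree. Errors grow by a factor $\cO(D\log^2n)$. Place the variables of an interval at its first site. Edges of level $r$ are translations by $\cO(D)$ multiples of $3^rg$. They start where $L\mid i_d$ and $3^r\mid s$, which happens at most once among $3^rL$ consecutive sites in any direction $\sigma$. This gives (N1)--(N3).
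\end{proof}

Let $\chi_k(i):=\exp(2\pi\ii\,k\cdot i/m)$, and let $P_H$ be the Fourier projection onto a set $H\subseteq[0,m)^d$. Call $H$ \emph{simple} if it is defined in $[0,m)^d$ by interval conditions on $v\cdot k$ for the three vectors $v=(s,\dots,s,1)$, $s\in\{0,\pm1\}$.

\begin{lemma}\label{coord}
For simple $H$ there is a computable map $W:\C^{\Z_m^d}\to\C^{|H|}$, using no reflections, with $W=WP_H$ and $\|P_Hu\|\le K_0\|Wu\|$. There is an involution of the outputs which conjugates $Wu$ whenever $P_Hu$ has real Fourier coefficients.
\end{lemma}

\begin{proof}
We use induction on the dimension, for all powers $m\le n$ of $3$. In dimension zero, or if $H=[0,m)^d$, take the identity. Otherwise partition $H$ into maximal triadic cubes. Consider those of side $N/3$, with parents $N\kappa+[0,N)^d$, where $\kappa\in[0,L)^d$ and $L=m/N$.

A parent meets both $H$ and its complement, so $\kappa$ lies on one of $\cO(1)$ hyperplanes $v\cdot\kappa=r$. On such a hyperplane, all remaining conditions are interval conditions on $|\kappa'|$. Hence $H$ is a disjoint union of $\cO(\log n)$ sets
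\[
 S\,=\,\{N\kappa+\xi:\ v\cdot\kappa=r,\ \kappa'\in H',\ \xi\in E\},
\]
where $H'\subseteq[0,L)^{d-1}$ is simple and $E\subseteq[0,N)^d$ is a triadic cube. After a bounded subdivision, the side $b$ of $E$ satisfies $d(b-1)<N$. For $\xi\in E$, the condition $v\cdot\kappa=r$ is then an interval condition on $v\cdot k$.

We first project onto this interval condition. To do so, filter along the axes into $\cO(1)$ cubes on which $v\cdot k$ takes at most $m$ consecutive values, and then filter along $v$. We keep only the sites $Lx+(z,0)$ with $x\in\Z_N^d$ and $z\in[0,L)^{d-1}$. Filters with steps $L\be_j$ now select $\xi\in E$ and cancel the factor $\exp(2\pi\ii\,\xi'\cdot z/m)$. This leaves
\[
 \sum_{v\cdot\kappa=r,\ \xi\in E}\hat u(N\kappa+\xi)\,e^{2\pi\ii\,\xi\cdot x/N}\,e^{2\pi\ii\,\kappa'\cdot z/L}.
\]
For each of the $b^d$ multiples $x$ of $N/b$, apply the map of $H'$ in the variable $z$. Its edges have length less than $L$ and start where $L\mid i_d$, so (N2) follows from (N1). We obtain $|S|$ outputs.

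By induction and equispaced interpolation, the outputs control the sum restricted to $\kappa'\in H'$ for all real $x$ and $z$. Since $\kappa_d=r-s|\kappa'|$, each value of $P_Su$ is a value of this sum times a unimodular factor. The involution combines $x\mapsto-x$ with that of $H'$.
\end{proof}

Put $H(h):=\{a\in[0,m)^d:|a|\le h\}$. Let $\cU(\gamma,h)\subseteq\R^{\Z_m^d}$ be spanned by the values of the $T_a$, $a\in H(h)$, on the shifted lattice $(\gamma+2\pi\Z^d)/m$.

\begin{theorem}\label{real}
For $\gamma\in[-\pi,\pi]^d$ and $h\ge0$ there is a computable map $W:\R^{\Z_m^d}\to\R^{|H(h)|}$ such that, for all $u$,
\[
 \|u\|\,\le\,K_0\big(\|Wu\|+\dist(u,\cU(\gamma,h))\big).
\]
\end{theorem}

\begin{proof}
It suffices to consider $u\in\cU(\gamma,h)$. In each coordinate apply the filter $e^{-\ii k\gamma_j/m}$, $|k|<m/2$. It maps the values of $\cos(a\theta_j)$ to $\re\chi_a$ if $a<m/2$, and otherwise to a real combination of $\re\chi_{m-a}$ and $\im\chi_{m-a}$. In each coordinate $j<d$ then apply
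\[
 P_0+P_+(1+R_j^0)-\ii P_-(1-R_j^0),
\]
where $P_0,P_+,P_-$ select the zero, positive and negative frequencies. For $0<k<m/2$ this maps $\re\chi_k$ to $\chi_k$ and $\im\chi_k$ to $\chi_{m-k}$. All these maps have inverses of norm at most $K_0$.

Since $H(h)$ is downward closed, the result $\tilde u$ is a real combination of the functions $\chi_{k'}\otimes\re\chi_{k_d}$ with $|k'|+k_d\le h$, and $\chi_{k'}\otimes\im\chi_{k_d}$ with $|k'|+m-k_d\le h$, where $0\le k_d<m/2$. Its parts with positive and with negative last frequency have equal norms. The part with $0\le k_d<m/2$ is supported on the simple sets
\begin{gather*}
 H_0=\{k_d=0,\ |k'|+m\le h\},\qquad H_1=\{|k'|+k_d\le h<|k'|+m-k_d\},\\
 H_2=\{0<k_d<m/2,\ |k'|+m-k_d\le h\},
\end{gather*}
and its coefficients on $H_0$ and $H_1$ are real. Apply Lemma~\ref{coord} to each set. For $H_2$ keep the real and imaginary parts of the outputs. For $H_0$ and $H_1$ keep only their sum, which suffices because of the involution. The number of outputs is $|H_0|+|H_1|+2|H_2|=|H(h)|$.
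\end{proof}

\subsection{Upper bound for the large cubes}

We now realize these networks on the curves. A \emph{gate} is a functional $\partial_vf(\theta)$, where $\theta$ is a crossing and $\|v\|\le K/n$.

\begin{theorem}\label{large}
One can choose $B\le(\log n)^C$ with the following property. Let $Q$ be a large cube, let $Y_Q\subseteq Y$ be a set of probes of $Q$ with numbers $h_y\ge0$ attached, and let $0<\varepsilon<1$. The crossing conditions of $Q$ can be supplemented by point evaluations and gates, to a family of size at most $\dim V(N_Q,h_Q)+\sum_{y\in Y_Q}|H(h_y)|$, such that
\begin{align}
 \|f_Q\|&\,\le\,K(\Delta'+\varepsilon\|f\|),\label{large1}\\
 \|u_y(f)\|&\,\le\,K\big(\Delta'/\varepsilon+\dist(u_y(f),\cU(\gamma,h_y))\big)\label{large2}
\end{align}
for all $f\in\Pi_n$ and $y=(\gamma,j)\in Y_Q$. Here $\Delta':=\Delta(f)+\sum_{Q'\prec Q}\|f_{Q'}\|+\varepsilon^2\|f\|$, and $K$ does not depend on $\varepsilon$.
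\end{theorem}

\begin{proof}
By symmetry, let the probes have direction $1$. For each probe $y=(\gamma^0,1)$ take a network of cost $K_0$ whose map $\widetilde W$ is so close to $W$ that it also satisfies the inequality of Theorem~\ref{real}. Let $M$ be a power of $3$, which we will choose of the order of a large power of $\log n$. The quantities $K_0$ do not depend on $M$.

\emph{Step 1: wires.} A \emph{wire} is a run of sites $i,i+\one,i+2\cdot\one,\dots$ which carries one variable. A \emph{link} joins a site $i$ of one wire to the site $R_j^si$ of another, and passes on a prescribed multiple of the variable. An \emph{adder} is a wire of seven sites, with incoming links at its two ends and one outgoing link at its centre. Its variable is a convex combination of the two incoming values. The weights will lie in $[1/8,7/8]$, and we compensate for them in the incoming links. Input wires have no incoming link, and all remaining wires have exactly one.

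A \emph{unit} is a single wire, or a linked pair of one-site wires at distinct sites. Between different units we only allow links of the kind $R_1^0$. Two units with a common site $i$ can be joined through a one-site wire at $R_1^0i$.

Give each variable of the network a one-site wire. Form sums by adders at the same site, and copy each output to a wire of its own. A reflection is realized by a pair, or is omitted if it fixes the site. A translation is split as $w=w_d\one+\sum_{j<d}(w_j-w_d)\be_j$. To move by $(2l+s)\be_j$ with $s\in\{0,1\}$, we move by $l\one$, apply $R_j^0$, move by $-l\one$, and apply $R_j^s$. The new system satisfies (N3) with a bound $K_0$, and each wire has at most $K_0$ links.

The \emph{scale} $L\le m$ of a wire is the least power of $3$ which is at least its number of steps. Reflections map runs in direction $\one$ to runs in directions $\sigma$. So by (N1) and (N2), at most $K_0$ wires of scale $L$ start among any $L$ consecutive sites in direction $\one$.

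\emph{Step 2: placing the wires.} Let $o=2$ for an adder and $o=1$ otherwise, and put $\lambda:=\min(ML,m)$. The \emph{slot} of a wire is the site reached from its start by moving in direction $-\one$ until $L\mid i_d$. The \emph{class} of a wire consists of $o$, $L$, and this value of $i_d$ modulo $\lambda$. Both wires of a pair have the same class.

Colour the units other than the inputs so that two of them differ whenever they are linked, or have the same scale and a common slot. A greedy colouring needs $K_0$ colours. Assign a separate layer to each combination of class and colour. We take it from the row of $y$, with a representative $\gamma\in[-\pi,\pi]^d$ satisfying
\[
 \gamma_j=\gamma_j^0\quad(j>1),\qquad|\gamma_1+\gamma_1^0|\le1/M.
\]
We need $MK_0$ layers for each of the $\cO(1)$ probes of the row, and at least $B/(2\pi M)-1$ are eligible. So with $B$ of order $M^2K_0$, all these layers can be distinct from each other and from those of the probes. The inputs are placed on the layer $\gamma^0$, with $\lambda=1$.

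On the layer $\gamma$ put $\theta_i^\gamma(t):=(\gamma+2\pi i+t\one)/m$. Site $i$ corresponds to $t=0$, and $\theta_{i+\one}^\gamma(t)=\theta_i^\gamma(t+2\pi)$, so a wire is a segment of a line. Modulo sign changes,
\[
 \theta_i^\gamma(t)=\theta_{R_j^si}^\gamma(t)\ \text{ for }t=-\gamma_j-\pi s,\qquad
 \theta_i^\gamma(t)=\theta_{R_1^0i}^{\tilde\gamma}(t)\ \text{ for }t=-\frac{\gamma_1+\tilde\gamma_1}2.
\]
Thus every link is located at a crossing of type $j<d$ with $|t|\le2\pi$. We call this point a \emph{tap} of both wires. An input wire has an additional tap at $t=0$. An output wire has an additional tap at a regular point with $|t|\le2\pi$.

The \emph{defining taps} are those of the incoming links and the additional taps of the inputs. Each line of a used layer has $\nu=m/\lambda$ equispaced slots. For an empty slot we declare $o$ regular points to be its defining taps, within distance $C$ of it and at least $2\pi$ apart in $t$. So each slot has $o$ defining taps. On unused lines put $\nu=0$.

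\emph{Step 3: one line.} Apply Lemma~\ref{grid} with $2h_Q+1-4(d-1)N_Q-o\nu\asymp n$ points, where $F$ consists of the regular points and the zeros of $Z_0\Omega_Q$. Add the evaluations at these points to the family, and put $Z:=Z_0Z_1$.

On the line, $f=\Omega_Qf_Q+\sum_{Q'\prec Q}\Omega_{Q'}f_{Q'}$, and $|\Omega_Q|\ge1/K_0$ at the zeros of $Z$. Interpolate $f_Q$ first at the zeros of $Z_0$, then at those of $Z_1$, and take real parts. By Lemmas~\ref{div}(b) and~\ref{grid},
\[
 f_Q\,=\,g+Zq,\qquad\deg g\le h_Q,\quad\|g\|\le K\Delta',\quad q\in\cT_{o\nu}\text{ real},
\]
with $q=0$ if $\nu=0$. Consequently
\begin{alignat}{3}
 f&=\Omega_QZ\,q+\cO(K\Delta'),&\quad&1/K_0\le|\Omega_QZ|\le C&\quad&\text{at regular points},\label{reg}\\
 \partial_{\one}f&=\Omega_QZ'q+\cO(nK\Delta'),&&|\Omega_QZ'|\ge n/K_0&&\text{at crossings of type }j<d.\label{cro}
\end{alignat}
Let $q_*$ be the maximum of $|q|$ over the defining taps of the line. We claim that $\|q\|\le K_0Mq_*$, and that each wire behaves as described in Step 1, up to an error $K_0q_*/M$.

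If $o=1$ and $\lambda=m$, then $q$ is constant. In the other cases with $o=1$, the taps of a slot lie within $C\lambda/M$ of it in $t$, and $q$ has exponential type at most $1/\lambda$ in $t$. So $q$ varies by at most $C\|q\|/M$ there. Interpolation at the slots gives $\|q\|\le C\log n\,(q_*+C\|q\|/M)$, which proves the claim.

If $o=2$, then $\lambda=9M$, and near a slot $q$ is affine up to an error $C\|q\|/M^2$. Lemma~\ref{div}(b), with double zeros at the slots, gives $\|q\|\le K_0M(q_*+\|q\|/M^2)$. This again proves the claim. The outgoing tap of an adder lies between the two incoming ones, at distance at least $2\pi$ from each, and these are at most $16\pi$ apart. So the weights lie in $[1/8,7/8]$.

\emph{Step 4: the conditions.} We add one condition for each defining tap.
\begin{itemize}
\item For an empty slot, evaluate $f$ at the tap. By \eqref{reg}, $q=\cO(K\Delta')$ there.
\item For a link, the derivatives along the two lines are $\partial_{\one}f$ and $\partial_{\one-2\be_j}f$ at the same point. Divide them by their factors $\Omega_QZ'$ and combine them as the link prescribes. This is a gate, and by \eqref{cro} the link holds up to $\cO(K\Delta')$.
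\item For the input at site $i$, evaluate $f$ at $\theta_i^{\gamma^0}(0)+\varepsilon\be_1/m$. By Taylor's formula and \eqref{reg}, $-\Omega_QZq=\varepsilon u_y(f)(i)+\cO(K\Delta')$ at the tap. We include the factor $-\Omega_QZ$ in the outgoing links.
\end{itemize}
Each line now carries $2h_Q+1-4(d-1)N_Q$ conditions besides the crossing conditions. By Lemma~\ref{count} the size is at most $\dim V(N_Q,h_Q)$. Finally, add the evaluations at the $\sum_y|H(h_y)|$ additional taps of the outputs.

\emph{Step 5: the estimates.} Fix $y$ and put $u=u_y(f)$. Let $q_y$ be the maximum of $q_*$ over the lines used for $y$. The values at the taps satisfy the network equations with input $\varepsilon u$, up to errors $K\Delta'+K_0q_y/M$. The outputs obey the same bound. By (N3),
\[
 q_y\,\le\,K_0(\varepsilon\|u\|+q_y/M)+K\Delta',\qquad
 \varepsilon\|\widetilde Wu\|\,\le\,K_0q_y/M+K\Delta'.
\]
For large $M$ this gives $q_y\le K_0\varepsilon\|u\|+K\Delta'$ and $\|\widetilde Wu\|\le K_0\|u\|/M+K\Delta'/\varepsilon$. We choose $M$ so large that the term $K_0\|u\|/M$ is absorbed in Theorem~\ref{real}, and then choose $B$ as in Step 2. This proves \eqref{large2}.

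Since $\|u\|\le K\|f\|$, Step 3 gives the bound \eqref{large1} on $\cC_Q$. Lemma~\ref{newton}, applied to $\Omega_Qf_Q$, extends it to all $\theta$ whose last coordinate is $j$-admissible for all $j<d$. Every arc of length $1/(2n)$ contains such a value, so \eqref{large1} follows from Bernstein's inequality.
\end{proof}

\section{Interpolation}\label{sec:int}

\subsection{Lower bound}

The following bound is known, see \cite{SV} and the discussion in \cite{BDV}.

\begin{theorem}\label{lower}
Every unisolvent set satisfies $\Lambda(X)\ge c\,(\log n)^d$.
\end{theorem}

Indeed, compose interpolation with the average over sign changes, and average the result over all translations of $\T^d$. By \eqref{tent} we obtain the Fourier multiplier which equals $2^{-|k|_0}$ for $|k|\le n$ and vanishes otherwise, where $|k|_0$ counts the non-zero entries. The multiplier $2^{|k|_0}$ has norm at most $3^d$. The projection onto $\{k\in\Z^d:|k|\le n\}$ has norm of order $(\log n)^d$ by \cite{SV}.

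\subsection{Upper bound}

\begin{theorem}\label{main}
For every $d\ge3$ there is a constant $C_d$ such that, for every $n\ge2$, some set $X\subset[-1,1]^d$ is unisolvent for $\Pi_n$ and satisfies
\[
 \Lambda(X)\,\le\,C_d\,(\log n)^{C_d}.
\]
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Fix $B$ as in Theorem~\ref{large}, so that $K\le(\log n)^C$.

\emph{Step 1: selecting the probes.} We go through the integers $t\le2\beta$ in increasing order. Let $\cJ_t$ be the subspace of $\cI_t$ annihilated by the probes selected so far. Select a set $Y_t$ of $\dim\cJ_t$ probes from $Y$ whose determinant on $\cJ_t$ has maximal modulus. Then $\cI_t=\cI_{t-1}\oplus\cJ_t$, and only $\cO(1)$ of the spaces $\cJ_t$ are non-zero. By Cramer's rule and Lemma~\ref{probes}, the basis of $\cJ_t$ dual to $Y_t$ is bounded by $K$.

Attach $h_y:=n-tm$ to $y\in Y_t$. By \eqref{Dform}, $\sum_y|H(h_y)|=\dim\cD$. Moreover, the component of $f\in\Pi_n$ in $\cD$ can be written as $\sum_tf_t$, where
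\[
 f_t\,=\,\sum_{a\in H(n-tm)}T_a(\theta)\,p_{a,t}(m\theta),\qquad p_{a,t}\in\cJ_t.
\]
For $y=(\gamma,j)\in Y_t$ we have $u_y(f_t)\in\cU(\gamma,h_y)$, and $u_y(f_{t'})=0$ for $t'>t$. Since $\gamma/m$ is regular, all $|\sin\gamma_i|$ are at least $c/B$. Lemma~\ref{div}(b) therefore gives
\begin{equation}\label{ft}
 \|f_t\|\,\le\,K\max_{y\in Y_t}\|u_y(f_t)\|.
\end{equation}

\emph{Step 2: a norming family.} Number the large cubes as $Q^1,\dots,Q^R$, compatibly with $\prec$. Apply Theorem~\ref{large} to $Q^s$ and its selected probes, with the parameter $\varepsilon_s:=\varepsilon^{R+1-s}$. Add the family of Theorem~\ref{small}. By \eqref{split}, the total size is at most $\dim\Pi_n$.

Induction in \eqref{large1} gives $\|f_{Q^s}\|\le K(\Delta(f)+\varepsilon_s\|f\|)$. So for each large cube,
\[
 \Delta'/\varepsilon_s\,\le\,KE,\qquad\text{where}\quad E:=\varepsilon^{-R}\Delta(f)+\varepsilon\|f\|.
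\]
As $\cD$ vanishes on the curves, Theorem~\ref{small} bounds the component of $f$ in $\cS$ by $KE$. Thus $\|f-\sum_tf_t\|\le KE$. Now \eqref{large2} and \eqref{ft} give $\|f_t\|\le K(E+\sum_{t'<t}\|f_{t'}\|)$. After $\cO(1)$ steps we arrive at $\|f\|\le KE$. Taking $\varepsilon=1/(2K)$, and recalling that $R=\cO(1)$, we conclude that
\begin{equation}\label{norming}
 \|f\|\,\le\,K\Delta(f)\qquad\text{for all }f\in\Pi_n.
\end{equation}

\emph{Step 3: replacing derivatives by values.} Let $0<\eta<1$. The crossing conditions of type $j<d$ are already point evaluations. Replace a gate $\partial_vf(\theta)$ by the evaluation at $\theta+\eta v$. Since $\theta$ is also a node, a difference quotient approximates the gate up to $K\eta\|f\|$.

At a crossing of type $d$, consider the Taylor polynomials of degree $d-2$ of $f$ along all lines of the curve through this node. As $f$ ranges over all polynomials, these tuples form a space of some dimension $\delta\le C$. This is the contribution of the node to $\delta_Q$, because conditions at different nodes are independent. Evaluate each Taylor polynomial at the offsets $l\eta/n$, $0\le l\le d-2$. Select $\delta$ of these evaluations with determinant of maximal modulus, and use the corresponding points as nodes. By Cramer's rule the selected evaluations control all the others, and hence they control the crossing conditions up to a factor $C\eta^{2-d}$. They differ from the values of $f$ by $\cO(\eta^{d-1}\|f\|)$.

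We obtain a set $X$ with $|X|\le\dim\Pi_n$ and
\[
 \Delta(f)\,\le\,C\eta^{2-d}\max_X|f|+K\eta\|f\|.
\]
We insert this into \eqref{norming} and take $\eta$ to be a sufficiently small negative power of $\log n$. This completes the proof.
\end{proof}

Jackson's theorem and the known results for $d\le2$ now give the following summary.

\begin{corollary}
In every dimension, the smallest Lebesgue constant for interpolation of total degree $n$ on the cube lies between two positive powers of $\log n$ for large $n$. There is a sequence of unisolvent sets whose interpolants converge uniformly for every H\"older continuous function. For functions in $C^s([-1,1]^d)$, $s>0$, the error is $\cO(n^{-s}(\log n)^{C_d})$.
\end{corollary}

\section{Conclusions}\label{sec:conc}

We have shown that interpolation of total degree on the cube can be carried out with exactly $\dim\Pi_n$ nodes and a polylogarithmic Lebesgue constant, in every dimension and for every degree. The tent transformation enters twice. Aliasing on shifted lattices describes the part of a polynomial which sampling along lines misses, and the crossings of the transformed lines allow us to recover that part from point values.

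Our exponent $C_d$ is large and the nodes are not intended for practical computation. We have not decided whether the exact order $(\log n)^d$ of Theorem~\ref{lower} can be attained for $d\ge3$.

\end{document}
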